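\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[Stability of K\"ahler-Ricci solitons]{Perelman's entropy and
nonlinear stability of K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which small deformations of a compact K\"ahler-Ricci soliton
are stable under the K\"ahler-Ricci flow, and prove a uniform entropy gap
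for the others. This settles a conjecture of Tian, Zhang and Zhu. It
follows that non-positivity of the second variation of Perelman's entropy
in the canonical class is equivalent to dynamical stability, and also to
maximality of the entropy over the whole deformation class. We also
classify the ancient K\"ahler-Ricci flows which come out of the soliton.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper concerns Perelman's entropy $\lambda$ near a K\"ahler-Ricci
soliton when the complex structure is allowed to move. Let $(M,J_0)$ be a
Fano manifold of dimension $n$ with a soliton $g_0$. Thus
$$\Ric(g_0)+\nabla^2f_0=g_0,$$
and $X=\frac12\nabla f_0$ is real holomorphic. Modulo diffeomorphisms,
$g_0$ is a fixed point of the K\"ahler-Ricci flow
\begin{equation}\label{flow}
\partial_tg=-\Ric(g)+g.
\end{equation}
Call a K\"ahler structure $(g,J)$ \emph{canonical} if its K\"ahler class is
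$2\pi c_1(M,J)$. For $X=0$, Tian and Zhu \cite[Theorem 3.1]{TZ3} proved that
the second variation of $\lambda$ is non-positive along canonical K\"ahler
structures, and they conjectured an analogue for solitons. For $X\ne0$ the
sign depends on the splitting
$$H^1(M,\Theta)=H_-\oplus H_0\oplus H_+$$
by the weights of $X$, and the unstable part $H_+$ can be non-zero
\cite{WZ,TZZ}. Tian, Zhang and Zhu \cite{TZZ} proved that the flow on the
deformation $M_\tau$ converges smoothly for small $\tau\in H_0$. They also
treated the case $H_+=0$, under the extra assumption that every small
deformation in $H_0$ admits a soliton. They conjectured that the stable
deformations are exactly those in $H_-\oplus H_0$
\cite[Conjecture 0.4]{TZZ}.

We prove this conjecture, with a uniform gap (Theorem \ref{main}). For small
$\tau\in H_-\oplus H_0$, the flow from any canonical metric on $M_\tau$
converges smoothly to a soliton of entropy $\lambda(g_0)$. For every other
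small $\tau$, the limit of the entropy is at least $\lambda(g_0)+\delta$,
where $\delta>0$ does not depend on $\tau$.

This leads to a version of the theorem of Tian and Zhu for all solitons
(Theorem \ref{equiv}). The second variation is non-positive if and only if
$g_0$ is dynamically stable, and if and only if $g_0$ maximizes $\lambda$
among the canonical metrics on \emph{all} Fano manifolds deformation
equivalent to $M$. No integrability or reductivity is assumed. We then
describe the unstable directions. The ancient K\"ahler-Ricci flows which
come out of $g_0$, in arbitrary K\"ahler classes, are classified by
$(H_+\times H^2(M,\R))/K$, where $K$ is the group of holomorphic isometries
of $g_0$ (Theorem \ref{ancient}).

Section 1 fixes notation and recalls the second variation. Section 2 bounds
the entropy in the directions of non-positive weight. The stability theorems
are proved in Section 3, and ancient solutions are treated in Section 4. In
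Section 5 we show that both signs of the weights occur.

\section{The second variation and the weights of $X$}

For a Riemannian metric $g$ on $M$ put
$$W(g,f)=\int_M\Big[\tfrac12(R+|\nabla f|^2)+f\Big]e^{-f}dV_g,\qquad
\lambda(g)=\inf\Big\{W(g,f):\int_Me^{-f}dV_g=1\Big\}.$$
On canonical metrics this is the entropy of \cite{TZ3,TZZ} up to an
increasing affine change. It is invariant under diffeomorphisms, continuous
in the $C^2$-topology, and non-decreasing along \eqref{flow} \cite{Pe}. We
normalize $f_0$ so that $\nu=e^{-f_0}dV_{g_0}$ has mass one. Then $f_0$ is
the minimizer for $g_0$, and
\begin{equation}\label{sol}
\tfrac12\big(\Delta f_0-|\nabla f_0|^2\big)=-f_0+\int_Mf_0\,\nu,\qquad
\lambda_0:=\lambda(g_0)=n+\int_Mf_0\,\nu .
\end{equation}
For a Fano manifold $N$, let $\Lambda(N)$ be the supremum of $\lambda$ over
its canonical metrics. The flow from such a metric exists for all $t\ge0$
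\cite{Ca}. We use three further known results.

\smallskip
\noindent(A) \cite[Lemmas 2.2 and 3.1]{SW}. Fix $k$ large and
$\gamma\in(0,1)$. For $g$ in a $C^{k,\gamma}$-neighborhood of $g_0$, the
minimizer $f_g$ is unique and depends analytically on $g$. With
$S(g)=g-\Ric(g)-\nabla^2f_g$, one has
\begin{equation}\label{loj}
\delta\lambda(h)=\frac12\int_M\langle S(g),h\rangle e^{-f_g}dV_g,\qquad
|\lambda(g)-\lambda_0|^{\theta}\le C\|S(g)\|_{L^2}
\end{equation}
for some $\theta\in(\frac12,1)$.

\smallskip
\noindent(B) \cite{DS}. Along the flow from any canonical metric on $N$,
the entropy tends to $\Lambda(N)$.

\smallskip
\noindent(C) That flow converges to a soliton on a $\mathbb Q$-Fano variety,
smoothly on the regular part \cite{Ba,CW,CSW,WZ}, and the limit does not
depend on the initial metric \cite{HL}. In particular, if one such flow on
$N$ converges smoothly modulo diffeomorphisms to a smooth soliton, then all
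of them converge in this way to the same soliton.

\smallskip
Let $\Theta$ be the tangent sheaf of $(M,J_0)$, and put $\eta=H^0(M,\Theta)$
and $H=H^1(M,\Theta)$. We represent $H$ by forms which are harmonic with
respect to $g_0$ and $\nu$. The compact group $K$ of holomorphic isometries
of $g_0$ acts unitarily on $\eta$ and $H$ by push-forward. Since
$H^2(M,\Theta)=0$, Kuranishi's construction \cite{Ku} with the measure $\nu$
gives complex structures $J_\tau$ for all $\tau$ in a ball $B\subset H$. We
shrink $B$ when needed. The manifolds $M_\tau=(M,J_\tau)$ are the fibres of a
holomorphic family
$$\pi:\cM=M\times B\to B,\qquad \mathcal J=J_\tau\oplus i,$$
whose Kodaira-Spencer map at $0$ is an isomorphism. The diagonal action of
$K$ on $\cM$ is holomorphic, because the solution of Kuranishi's equation is
unique. By \cite[Section 2]{TZZ}, the K\"ahler form $\omega_0$ of $g_0$ is a
K\"ahler form on every $M_\tau$. Put $g_\tau=\omega_0(\cdot,J_\tau\cdot)$.

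The Killing field $\xi=J_0X$ generates a dense subgroup of a central torus
$T\subset K$. Write the action of $\exp(s\xi)$ on $H$ as $e^{isA}$, and on
$\eta$ as $e^{isA_\eta}$. The operators $A$ and $A_\eta$ are Hermitian, and
$A_\eta=-[X,\cdot\,]$. Let $H_-$, $H_0$, $H_+$ be the negative, null and
positive spaces of $A$, and let $\tau_+$ be the $H_+$-component of $\tau$.
The field $X$ extends to the real holomorphic vector field
\begin{equation}\label{cX}
\cX=-\mathcal J(\xi,iA\tau)=(X_\tau,A\tau),\qquad
X_\tau=-J_\tau\xi=\tfrac12\nabla^{g_\tau}f_0,
\end{equation}
on $\cM$.

The next formula is known in several forms \cite{Wa,HM,Pa,TZZ}. We include a
proof to fix the sign.

\begin{proposition}\label{second}
Let $h_\tau=\frac{d}{ds}g_{s\tau}|_{s=0}$. Then
$$\delta^2\lambda(h_\tau,h_\tau)
=\frac12\int_M\langle h_{A\tau},h_\tau\rangle\,\nu .$$
In particular, $H_-$ and $H_0$ are the spaces called $A_-$ and $Z$ in
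\cite{TZZ}.
\end{proposition}

\begin{proof}
Since $\cX$ is holomorphic, $L_{X_\tau}J_\tau=-\partial_{A\tau}J_\tau$. The
form $L_{X_\tau}\omega_0=\ddb f_0$ has type $(1,1)$ on $M_\tau$. The Hessian
of $f_0$ with respect to $g_\tau$ is $L_{X_\tau}g_\tau$, so
$$S(g_{s\tau})=sh_{A\tau}+b_s-\nabla^2(f_{g_{s\tau}}-f_0)+O(s^2),$$
where $b_s$ is Hermitian for $J_{s\tau}$ and $b_0=0$. Differentiate at
$s=0$. The tensor $\dot b$ is Hermitian, so it is pointwise orthogonal to
$h_\tau$. The anti-Hermitian part of $\nabla^2\dot f$ corresponds to
$\bar\partial\nabla^{1,0}\dot f$, which is $L^2(\nu)$-orthogonal to the
harmonic form $\tau$. Now use \eqref{loj}.
\end{proof}

We also need the sign of the weights on $\eta$ (cf.\ the appendix of
\cite{TZ1}).

\begin{lemma}\label{sign}
We have $A_\eta\le0$. The operator $\mathcal L=\frac12\Delta-X+1$ is
self-adjoint on $L^2(\nu)$, and it is non-positive on functions of mean zero.
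\end{lemma}

\begin{proof}
Let $\Box\psi=g_0^{p\bar q}(\psi_{p\bar q}-(f_0)_p\psi_{\bar q})$. By
\cite{Fu}, $\Box$ is self-adjoint on $L^2(\nu)$, $\Box\le-1$ on functions of
mean zero, and $\psi\mapsto\nabla^{1,0}\psi$ identifies $\ker(\Box+1)$ with
$\eta$. The conjugate operator $\bar\Box=\Box+2i\xi$ obeys the same bound.
Since $\mathcal L=\frac12(\Box+\bar\Box)+1$, this gives the second assertion.
If $\psi\in\ker(\Box+1)$ corresponds to an eigenvector of $A_\eta$ with
eigenvalue $b$, then $\xi\psi=-ib\psi$. Hence $\bar\Box\psi=(2b-1)\psi$, and
$b\le0$.
\end{proof}

\section{The case of non-positive weights}

In this section we bound the entropy of all canonical metrics on a
deformation of non-positive weight. The first lemma is a form of the
inequality of He \cite{He} and Dervan-Sz\'ekelyhidi \cite{DS}. Its proof
follows theirs, combined with a case of Lempert's principle of least action
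\cite{Le}.

\begin{lemma}\label{path}
Let $N$ be a Fano manifold of dimension $n$. Let $\mu_t$, $t\ge0$, be a
smooth path of volume forms of mass one with $\Omega_t=-\ddb\log\mu_t>0$, and
put $u_t=-\partial_t\log\mu_t$. If $\int_Ne^{-u_t}\Omega_t^n/n!\to b$ as
$t\to\infty$, then $\Lambda(N)\le n+\log b$.
\end{lemma}

\begin{proof}
Let $g$ be a canonical metric with K\"ahler form $\omega$. Choose $f$ with
$\Ric(\omega)+\ddb f=\omega$ and $\int_Ne^{-f}dV_g=1$. After changing the
path for $t\le1$, we may assume $\mu_0=e^{-f}dV_g$. Since $R+\Delta f=2n$,
Jensen's inequality gives, for any bounded function $w$,
\begin{equation}\label{jensen}
\lambda(g)\le W(g,f)=n+\int_Nf\mu_0
\le n+\int_Nw\mu_0+\log\int_Ne^{-w}dV_g .
\end{equation}

Put $\varphi_t=-\log(\mu_t/\mu_0)$, so that $\Omega_t=\omega+\ddb\varphi_t$
and $\dot\varphi_t=u_t$. Fix $L>0$. Let $\psi_t$, $0\le t\le L$, be the weak
geodesic from $0$ to $\varphi_L$ \cite{Ch}, and take $w=\dot\psi_0$. The
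function $-\log\int_Ne^{-\psi_t}\mu_0$ is convex by \cite{Be}, and it
vanishes at both ends. Hence $\int_Nw\mu_0\le0$.

By \cite{Da}, a weak geodesic between smooth potentials has constant
$L^1$-speed and minimizes $L^1$-length. Comparing $\psi_t-ct$ with
$\varphi_t-ct$, we get
$$\int_N|w-c|\,\omega^n\le\frac1L\int_0^L\!\!\int_N|u_t-c|\,\Omega_t^n\,dt
\qquad\text{for all }c\in\R.$$
Taking $c$ large of either sign shows that $w$ and $u$ have the same mean. On
a compact interval $[p,q]$, the function $e^{-y}$ differs from
$\frac12\int_p^q|y-c|e^{-c}dc$ by an affine function. Therefore
$$\int_Ne^{-w}\omega^n\le\frac1L\int_0^L\!\!\int_Ne^{-u_t}\Omega_t^n\,dt.$$
Insert this in \eqref{jensen} and let $L\to\infty$.
\end{proof}

\begin{proposition}\label{upper}
Let $\mathcal N\to U$ be a proper holomorphic submersion with Fano fibres
$N_q$, equivariant for holomorphic actions of $T$. Suppose that the fibre
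over a fixed point $q_0$ is $(M,J_0)$ with its given action. Let $\Sigma$ be
the component of the fixed locus $U^T$ through $q_0$. Write
$\cX=-\mathcal J\xi$ on both $\mathcal N$ and $U$. If the $\cX$-orbit $q(t)$
of $q$ converges to a point of $\Sigma$ as $t\to+\infty$, then
$\Lambda(N_q)\le\lambda_0$.
\end{proposition}

\begin{proof}
Using a partition of unity on $U$ and averaging over $T$, choose a
$T$-invariant metric on $K^{-1}_{\mathcal N/U}$ whose curvature $\Omega$ is
positive on the fibres. We regard it as a family of volume forms $\mu_q$, and
we can arrange that each has mass one and that $\mu_{q_0}=\nu$. The flow
$\Phi_t$ of $\cX$ maps fibres biholomorphically to fibres. Define a smooth
function $u$ on $\mathcal N$ by $\partial_t\Phi_t^*\mu=-\Phi_t^*(u\mu)$.
Since $\mu$ is $T$-invariant, $u$ is a Hamiltonian:
$\Omega(\xi,\cdot)=-\frac12du$. Put
$$b(q)=\int_{N_q}e^{-u}\,\Omega^n/n!.$$

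Over $\Sigma$ the field $\xi$ is vertical, so $du$ vanishes on vectors which
are $\Omega$-orthogonal to the fibres. Symplectic parallel transport along
paths in $\Sigma$ therefore preserves $u$. Thus $b$ is constant on $\Sigma$.
Over $q_0$, \eqref{sol} gives $u=f_0-\int_Mf_0\nu$, so this constant is
$e^{\lambda_0-n}$. Now apply Lemma \ref{path} to the path
$\Phi_t^*\mu_{q(t)}$ on $N_q$, for which the integral in that lemma equals
$b(q(t))$.
\end{proof}

\begin{corollary}\label{local}
If $\tau\in B$ and $\tau_+=0$, then $\Lambda(M_\tau)\le\lambda_0$.
\end{corollary}

\begin{proof}
The orbit $e^{tA}\tau$ stays in $B$ and converges to a point of
$B^T=B\cap H_0$.
\end{proof}

Two Fano manifolds are \emph{deformation equivalent} if they are joined by a
chain of smooth proper families of Fano manifolds over connected bases.

\begin{corollary}\label{global}
If $H_+=0$, then $\Lambda(N)\le\lambda_0$ for every Fano manifold $N$
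deformation equivalent to $(M,J_0)$.
\end{corollary}

\begin{proof}
By boundedness \cite{KMM}, there is $m$ such that the $m$-th power of the
anticanonical bundle is very ample on every Fano $n$-fold. In the Hilbert
scheme, consider the Zariski open set of Fano manifolds embedded by this
complete linear system. It is smooth, because $H^1$ of the normal bundle
vanishes by Kodaira-Nakano vanishing. Its connected component $U$ through
$[M]$ is therefore an irreducible quasi-projective variety, and $N$ occurs
in $U$. The projective linear group $G\supset T$ acts on $U$ and on the
universal family.

Let $\Sigma\subset U$ be as in Proposition \ref{upper}. It is algebraic,
being a component of the fixed locus of the complexified torus. Let $U'$ be
the set of points whose $\cX$-orbit converges to a point of $\Sigma$. In a
Pl\"ucker embedding, $\cX$ is induced by a Hermitian matrix, and the limit of
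a point is its top non-zero eigencomponent. Hence $U'$ is constructible. By
Chevalley's theorem, so is $G\cdot U'$. By Proposition \ref{upper},
$\Lambda\le\lambda_0$ on $G\cdot U'$.

A $T$-equivariant trivialization of $\pi_*K_{\cM/B}^{-m}$ gives a
$T$-equivariant holomorphic map $B\to U$ sending $0$ to $[M]$. Since $H_+=0$,
its image lies in $U'$. The Kuranishi family is complete, so $G\cdot U'$
contains a classical neighborhood of $[M]$. Being constructible, it then
contains a non-empty Zariski open set, and so it is dense in $U$ in the
classical topology. Finally, $\Lambda$ is lower semicontinuous on $U$,
because a canonical metric extends smoothly to canonical metrics on the
nearby fibres and $\lambda$ is continuous. Hence $\Lambda\le\lambda_0$ on $U$.
\end{proof}

\section{The case of arbitrary weights}

Write $x=(g,J)$ for a smooth K\"ahler structure on $M$, and put
$x_\tau=(g_\tau,J_\tau)$. Let $\|\cdot\|$ be the $C^{k,\gamma}$-norm and
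$\cU_r=\{x:\|x-x_0\|<r\}$. As in \cite{TZ3}, let $\mathcal W$ be the set of
tensors $\dot g(0)$, where $(g(s),J(s))$ is a smooth path of canonical
K\"ahler structures starting at $x_0$. Our main results are the following.

\begin{theorem}\label{main}
There are $\epsilon,\delta>0$ such that the following holds for
$|\tau|<\epsilon$ and for the flow \eqref{flow} from any canonical metric on
$M_\tau$.
\begin{enumerate}
\item If $\tau_+=0$, then $\Lambda(M_\tau)=\lambda_0$. Modulo
diffeomorphisms, the flow converges smoothly, at least at a polynomial rate,
to a K\"ahler-Ricci soliton of entropy $\lambda_0$.
\item If $\tau_+\ne0$, then
$\lim_{t\to\infty}\lambda(g(t))=\Lambda(M_\tau)\ge\lambda_0+\delta$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{equiv}
The following are equivalent.
\begin{enumerate}
\item[(i)] The second variation of $\lambda$ at $g_0$ is non-positive on
$\mathcal W$.
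\item[(ii)] $H_+=0$.
\item[(iii)] $x_0$ is a local maximum of $\lambda$ among canonical K\"ahler
structures.
\item[(iv)] $\lambda(g)\le\lambda_0$ for every canonical metric $g$ on every
Fano manifold deformation equivalent to $(M,J_0)$.
\item[(v)] For each $r>0$, the flow from any canonical structure sufficiently
$C^{k+10,\gamma}$-close to $x_0$ stays in $\cU_r$ and converges smoothly to a
soliton, modulo diffeomorphisms.
\end{enumerate}
\end{theorem}

\begin{remark}
If $X=0$, then $A=0$ and (ii) holds. In that case (i) is the inequality of
\cite[Theorem 3.1]{TZ3}, and (v) is the stability theorem of \cite{SW}.
Theorem \ref{main} gives Conjecture 0.4 of \cite{TZZ}, read as follows. The
stable set is written there as $A_-\cup Z$ and described as a linear
subspace, so we take it to be $A_-\oplus Z$. The ``singular'' limit in the
unstable case must be allowed to be smooth, as Corollary \ref{pasq} shows.
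\end{remark}

To prove (2), we project the flow to $B$ and show that $\tau_+$ grows
exponentially, however small it is compared with $\tau$. The projection is
given by Kuranishi's completeness theorem with parameters (cf.\
\cite{Ku,Ho}).

Let $E=T\cM|_{M_0}$. In the cohomology sequence of
$0\to\Theta\to E\to\mathcal O\otimes H\to0$, the Kodaira-Spencer map is an
isomorphism and $H^1(M,\mathcal O)=0$. Hence
\begin{equation}\label{E}
H^0(M,E)=\eta,\qquad H^1(M,E)=0.
\end{equation}
We identify real and $(1,0)$ tangent vectors, and give $\cM$ the product
Riemannian metric. A map $I:M\to\cM$ near the inclusion $I_0$ of $M_0$ is
$\exp Y$ for a section $Y$ of $E$. Let $\Pi(I)\in\eta$ be the
$L^2$-projection of $Y$.

\begin{lemma}\label{gauge}
There is a smooth map $(J,a)\mapsto I(J,a)\in C^{2,\gamma}(M,\cM)$, defined
for almost complex structures $J$ which are $C^{1,\gamma}$-close to $J_0$ and
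for small $a\in\eta$, with $I(J_0,0)=I_0$ and $\Pi(I(J,a))=a$. If $J$ is
smooth and integrable, then $I(J,a)$ maps $(M,J)$ biholomorphically onto a
fibre of $\pi$. Every $J$-holomorphic map $C^{2,\gamma}$-close to $I_0$ is of
this form. In particular, $I(J_\tau,0)$ is the inclusion of $M_\tau$.
\end{lemma}

\begin{proof}
For $I=\exp Y$, transport the values of $\bar\partial_JI$ to $E$ by a complex
linear connection, and take the $(0,1)$-part with respect to $J_0$. This
gives an $E$-valued $(0,1)$-form $\zeta(J,Y)$, which vanishes exactly when
$I$ is $J$-holomorphic. Its linearization in $Y$ at $(J_0,0)$ is
$\bar\partial Y$. By \eqref{E} and the implicit function theorem, the system
$$\bar\partial^*\zeta(J,Y)=0,\qquad\Pi(\exp Y)=a$$
has a unique small solution, which depends smoothly on $(J,a)$.

Suppose that $J$ is integrable. In holomorphic coordinates $w^\alpha$ on
$\cM$, the components $\bar\partial_J(w^\alpha\circ I)$ of $\bar\partial_JI$
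are $\bar\partial_J$-closed. They are obtained from those of $\zeta$ by a
linear map which is $C^1$-close to the identity. Hence
$|\bar\partial\zeta|\le o(1)(|\zeta|+|\nabla\zeta|)$ as $(J,a)\to(J_0,0)$. On
the other hand, $\bar\partial^*\zeta=0$ and $H^1(M,E)=0$ give
$\|\zeta\|_{W^{1,2}}\le C\|\bar\partial\zeta\|_{L^2}$. Thus $\zeta=0$. Then
$\pi\circ I$ is holomorphic, hence constant. Since $I$ is $C^1$-close to
$I_0$, it is a diffeomorphism onto that fibre.
\end{proof}

The next lemma is the main point. It says that every infinitesimal
isomorphism between fibres preserves $H_-\oplus H_0$, even when $\eta$ is not
reductive.

\begin{lemma}\label{fields}
Let $d=\dim\eta$. There are holomorphic vector fields
$\mathcal Z_1,\dots,\mathcal Z_d$ on $\cM$ which restrict to a basis of
$H^0(M_\tau,T\cM|_{M_\tau})$ for each $\tau\in B$. Their projections $z_j$ to
$B$ satisfy
$$|z_j(\tau)|\le C|\tau|,\qquad |z_j(\tau)_+|\le C|\tau_+|.$$
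\end{lemma}

\begin{proof}
By \eqref{E} and Grauert's theorem, $\pi_*T\cM$ is locally free of rank $d$
near $0$, with fibres $H^0(M_\tau,T\cM|_{M_\tau})$. Extend a basis of
$T$-weight vectors of $\eta$ to holomorphic sections, and average each one
over $T$ against its character. We get a frame with
$$\exp(s\xi)_*\mathcal Z_j=e^{isb_j}\mathcal Z_j,$$
where $b_j\le0$ by Lemma \ref{sign}. The holomorphic function
$d\pi(\mathcal Z_j)$ is constant on the fibres, so it defines a holomorphic
vector field $z_j$ on $B$. We have $z_j(0)=0$, because the elements of $\eta$
are vertical.

Take linear coordinates $\tau_p$ in which $A$ is diagonal, with eigenvalues
$\ell_p$. A monomial $\prod_q\tau_q^{m_q}\,\partial/\partial\tau_p$ can occur
in $z_j$ only if $\sum_qm_q\ell_q=\ell_p-b_j$. If $\ell_p>0$, this sum is
positive, so the monomial contains a coordinate of $H_+$. Thus $z_j(\tau)_+$
vanishes on $\{\tau_+=0\}$. The estimates follow after shrinking $B$.
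\end{proof}

Let $(N,J_N)$ be a complex manifold, and let $\rho_t:N\to M$ be a smooth
family of diffeomorphisms with $\partial_t\rho_t=v_t\circ\rho_t$. Suppose that
$J(t)=\rho_{t*}J_N$ is close to $J_0$. For a path $a(t)$ near $0$ in $\eta$,
the maps
\begin{equation}\label{iota}
\iota_t=I(J(t),a(t))\circ\rho_t:N\to\cM
\end{equation}
are biholomorphisms onto fibres. Since $\dot J=-L_vJ$, we have
\begin{equation}\label{R}
\begin{aligned}
(\partial_t\iota_t-\cX\circ\iota_t)\circ\rho_t^{-1}
&=\partial_aI(\dot a)+\mathcal R(J,v,a),\\
\mathcal R(J,v,a)&=-\partial_JI(L_vJ)+dI(v)-\cX\circ I .
\end{aligned}
\end{equation}
The left side of the first line is a holomorphic section of $I^*T\cM$,
because the complex structure of $N$ is fixed. The map $\mathcal R$ is smooth
from $C^{2,\gamma}\times C^{2,\gamma}\times\eta$ to $C^0$, and
$\mathcal R(J_0,X,0)=0$.

Fix $r_0$ so small that (A) and Lemma \ref{gauge} apply on $\cU_{2r_0}$. Let
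$\tilde g(t)$ solve \eqref{flow} on $(N,J_N)$, and suppose that each
$(\tilde g(t),J_N)$ is isomorphic to a member of $\cU_{r_0}$. Let
$\rho_t^{-1}$ move along the vector field $-\frac12\nabla f_{\tilde g(t)}$. We
call $x(t)=\rho_{t*}(\tilde g(t),J_N)$ the \emph{modified flow}. It satisfies
\begin{equation}\label{mod}
v_t=\tfrac12\nabla f_{g(t)},\qquad \dot g=S(g),\qquad
\dot J=\tfrac12[J,S(g)],
\end{equation}
where $S(g)$ is regarded as an endomorphism in the last equation. By
continuous dependence on the initial data (cf.\ \cite[Lemma 3.3]{SW}),
\begin{equation}\label{short}
\sup_{0\le t\le1}\|x(t)-x_0\|\to0\quad\text{as }x(0)\to x_0\text{ in }
C^{k+10,\gamma}.
\end{equation}

\begin{lemma}\label{growth}
There are $c,C>0$ such that, for all small $r$ and any modified flow in
$\cU_r$, the path $\tau(t)=\pi\circ I(J(t),0)$ satisfies
\begin{equation}\label{ode}
\dot\tau=A\tau+\sum_jc_j(t)z_j(\tau),\qquad|c_j(t)|\le Cr,
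\end{equation}
and $\frac{d}{dt}|\tau_+|^2\ge2c|\tau_+|^2$.
\end{lemma}

\begin{proof}
Take $a=0$ in \eqref{R}. By (A) and \eqref{mod},
$|\mathcal R(J(t),v_t,0)|\le Cr$. Expand this holomorphic section in the
basis $\mathcal Z_j$ and apply $d\pi$. This gives \eqref{ode}. If $H_+=0$,
there is nothing more to prove. Otherwise, let $\ell$ be the least positive
eigenvalue of $A$. Lemma \ref{fields} gives
$\frac{d}{dt}|\tau_+|^2\ge2(\ell-Cr)|\tau_+|^2$.
\end{proof}

The last ingredient is the length estimate of Sun and Wang
\cite[Lemma 3.2]{SW}, which we need on both sides of the level $\lambda_0$.

\begin{lemma}\label{length}
There is $\kappa\in(0,1)$ with the following property. Let a modified flow be
defined on $[t_1-1,t_2]$. Put $e(t)=\lambda(g(t))-\lambda_0$ and
$\Psi=\operatorname{sgn}(e)|e|^\kappa$. Then for every $l$,
\begin{equation}\label{len1}
\int_{t_1}^{t_2}\|\dot x\|_{C^l(g(t))}\,dt
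\le C_l\big(\Psi(t_2)-\Psi(t_1)\big).
\end{equation}
If also $x(t)\in\cU_{r_0}$ on $[t_1,t_2]$, then
\begin{equation}\label{len2}
\|x(t_2)-x(t_1)\|\le C\big(\Psi(t_2)-\Psi(t_1)\big).
\end{equation}
The constants do not depend on the flow.
\end{lemma}

\begin{proof}
Choose $\beta\in(0,1)$ with $\kappa:=1-(2-\beta)\theta>0$. On $[t_1,t_2]$,
Shi's estimates bound all derivatives of the curvature. Elliptic regularity
for the Euler-Lagrange equation of $f_g$ then bounds all derivatives of $S$.
By interpolation and \eqref{mod},
$\|\dot x\|_{C^l(g(t))}\le C_l\|S\|_{L^2}^\beta$. Where $e\ne0$, \eqref{loj}
gives
$$\dot\Psi\ge c|e|^{-(2-\beta)\theta}\|S\|_{L^2}^2\ge c'\|S\|_{L^2}^\beta .$$
Since $e$ is monotone, its zero set is empty, a point, or an interval on
which $S=0$. Integration gives \eqref{len1}. On $\cU_{r_0}$ we have
$\|\dot x\|\le C\|\dot x\|_{C^{k+1}(g(t))}$, and \eqref{len2} follows.
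\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show:

\smallskip
$(*)$ \emph{Let $0<r<r_0$. If $x=(g,J)$ is canonical and sufficiently
$C^{k+10,\gamma}$-close to $x_0$, and if $\Lambda(M,J)\le\lambda_0$, then the
modified flow from $x$ stays in $\cU_r$. It converges smoothly, at least at a
polynomial rate, to a soliton of entropy $\lambda_0$.}

\smallskip
Here $\Psi\le0$. So \eqref{len2} gives $\|x(t)-x(1)\|\le C|\Psi(1)|$ for
$t\ge1$, as long as the flow is in $\cU_r$. By \eqref{short}, it never leaves
$\cU_r$. By \eqref{len1} it has finite length in every $C^l$, so it converges
smoothly to a K\"ahler structure with $S=0$. By \eqref{loj}, the limit has
entropy $\lambda_0$, and $\frac{d}{dt}|e|\le-c|e|^{2\theta}$. Hence
$|e(t)|\le Ct^{-1/(2\theta-1)}$, and \eqref{len1} gives the rate.

(1) By Corollary \ref{local}, $(*)$ applies to $x_\tau$. Hence
$\Lambda(M_\tau)=\lambda_0$. By (C), the flow from any other canonical metric
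on $M_\tau$ converges smoothly to the same soliton, modulo diffeomorphisms.
The rate follows by applying $(*)$ at a late time, with that soliton in place
of $x_0$.

(2) Fix $r<r_0$ as in Lemma \ref{growth}, and start the modified flow at
$x_\tau$. By Lemma \ref{gauge}, $\tau(0)=\tau$. So
$|\tau_+(t)|\ge e^{ct}|\tau_+|$ as long as the flow is in $\cU_r$. Since $B$
is bounded, there is a first time $t_2$ with $\|x(t_2)-x_0\|=r$. Let $C$ be
the constant in \eqref{len2}. By \eqref{short}, we can choose $\epsilon$ so
that $|\tau|<\epsilon$ implies $\|x(t)-x_0\|\le r/2$ on $[0,1]$ and
$C|\Psi(1)|\le r/4$. Then \eqref{len2} gives $\Psi(t_2)\ge r/(4C)$. Thus
$$\Lambda(M_\tau)\ge\lambda(g(t_2))\ge\lambda_0+\delta,\qquad
\delta=\big(r/(4C)\big)^{1/\kappa}.$$
The assertion for an arbitrary initial metric follows from (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
Proposition \ref{second} gives (i)$\Rightarrow$(ii), and Corollary
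\ref{global} gives (ii)$\Rightarrow$(iv). By Lemma \ref{gauge}, every complex
structure near $J_0$ is isomorphic to some $J_\tau$. So (iv) implies (iii),
and by $(*)$ it also implies (v). Since $g_0$ is a critical point of
$\lambda$, (iii) implies (i). Finally, suppose $H_+\ne0$, and choose $r$ with
$\lambda<\lambda_0+\delta/2$ on $\cU_r$. By Theorem \ref{main}(2), the flow
from $x_\tau$ cannot stay in $\cU_r$ when $\tau\in H_+$ is small and
non-zero. Hence (v) implies (ii).
\end{proof}

\section{The case of ancient solutions}

In this section the K\"ahler class is arbitrary. Let $\tilde g(t)$, $t\ll0$,
be a K\"ahler solution of \eqref{flow} on a compact complex manifold
$(N,J_N)$. We say that it \emph{comes out of} $x_0$ if, for some
$t_i\to-\infty$, the structures $(\tilde g(t_i),J_N)$ converge smoothly to
$x_0$ modulo diffeomorphisms. Two solutions are \emph{isomorphic} if a fixed
biholomorphism identifies them for all sufficiently negative $t$. A quantity
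\emph{decays exponentially} if, for some $\varepsilon>0$, each of its
$C^l$-norms is $O(e^{\varepsilon t})$ as $t\to-\infty$.

\begin{theorem}\label{ancient}
The isomorphism classes of solutions which come out of $x_0$ are in bijection
with
$$\big(H_+\times H^2(M,\R)\big)/K .$$
The solution given by $(\tau,\alpha)$ lives on a manifold biholomorphic to
$M_{e^{tA}\tau}$ for all $t\ll0$, and its K\"ahler class is
$2\pi c_1+e^t\alpha$. Modulo diffeomorphisms, it converges exponentially to
$x_0$ as $t\to-\infty$. Translation of time by $s$ replaces $(\tau,\alpha)$
by $(e^{sA}\tau,e^s\alpha)$.
\end{theorem}

\begin{remark}
Thus the conditions of Theorem \ref{equiv} hold exactly when the soliton
itself is the only canonical solution which comes out of $x_0$.
\end{remark}

A \emph{normal form} of a solution is a family of biholomorphisms
$\iota_t=(F_t,\tau(t)):N\to M_{\tau(t)}$, $t\ll0$, such that
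\begin{equation}\label{normal}
\partial_t\iota_t=\cX\circ\iota_t,
\end{equation}
and such that $\tau(t)$ and $\omega(t)-\omega_0$ decay exponentially, where
$\omega(t)=F_{t*}\tilde\omega(t)$. Then $\tau(t)=e^{tA}\tau$ with
$\tau\in H_+$, and $[\omega(t)]=2\pi c_1+e^t\alpha$ with
$\alpha\in H^2(M,\R)$. We call $(\tau,\alpha)$ its \emph{data}. Let
$\alpha_\tau$ be the $g_\tau$-harmonic representative of $\alpha$. It depends
smoothly on $\tau$, and it has type $(1,1)$ because $h^{2,0}(M_\tau)=0$.

\begin{lemma}\label{exist}
For each $(\tau,\alpha)\in H_+\times H^2(M,\R)$ there is, up to isomorphism,
exactly one solution which has a normal form with data $(\tau,\alpha)$.
\end{lemma}

\begin{proof}
Put $\tau(t)=e^{tA}\tau$. The flow of $\cX$ identifies the fibres
$M_{\tau(t)}$, so $N$ and $\iota_t$ exist and are unique up to a fixed
biholomorphism. Equation \eqref{flow} becomes
\begin{equation}\label{nf}
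\partial_t\omega+L_{X_{\tau(t)}}\omega=-\Ric(\omega)+\omega
\quad\text{on }M_{\tau(t)}.
\end{equation}
Put $\hat\omega=\omega_0+e^t\alpha_{\tau(t)}$. The form
$\hat\omega-\Ric(\hat\omega)-\partial_t\hat\omega-L_{X_{\tau(t)}}\hat\omega$
is exact, and it has type $(1,1)$, as one sees by pulling it back to $N$. It
decays exponentially by the soliton equation. So it equals $\ddb\mathcal E$
on $M_{\tau(t)}$, where $\mathcal E$ decays exponentially and
$\int_M\mathcal E\nu=0$. Write $\omega=\hat\omega+\ddb\chi$ with
$\int_M\chi\nu=0$. Then \eqref{nf} says that, modulo functions of $t$,
$$\partial_t\chi=\log\frac{(\hat\omega+\ddb\chi)^n}{\hat\omega^n}
+\chi-X_{\tau(t)}\chi+\mathcal E .$$
After subtracting the mean, this takes the form
$$\partial_t\chi=\mathcal L\chi+\mathcal Q(\chi)+\mathcal E,\qquad
\mathcal Q(0)=0.$$
Let $|\cdot|_t$ be the parabolic $C^{2,\gamma}$-norm on $M\times[t-1,t]$. For
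some $\varepsilon>0$, we have $\mathcal E=O(e^{\varepsilon t})$, and the
differential of $\mathcal Q$ from this norm to the parabolic $C^\gamma$-norm
is bounded by $C(e^{\varepsilon t}+|\chi|_t)$.

Let $0<\varepsilon'<\varepsilon$. By Lemma \ref{sign}, $e^{s\mathcal L}$ has
$L^2(\nu)$-norm at most one on functions of mean zero for $s\ge0$. So the
exponentially decaying solutions are the fixed points of
$$\chi\mapsto\int_{-\infty}^te^{(t-s)\mathcal L}
\big(\mathcal Q(\chi)+\mathcal E\big)(s)\,ds .$$
By this $L^2$-bound and the interior Schauder estimate, the integral operator
is bounded from $C^\gamma$ to $C^{2,\gamma}$ with the weight
$e^{\varepsilon't}$ on $(-\infty,t_1]$, uniformly in $t_1$. For $t_1\ll0$ the
map is therefore a contraction of the set
$\{\chi:|\chi|_t\le e^{\varepsilon't}\text{ for }t\le t_1\}$. Its fixed point
decays exponentially by parabolic regularity. Any two exponentially decaying
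solutions lie in such a set if $\varepsilon'$ is small and $t_1\ll0$, so they
agree for $t\ll0$.
\end{proof}

\begin{lemma}\label{correct}
In the situation of \eqref{iota}, suppose that $J(t)-J_0$ and $v_t-X$ decay
exponentially. Then, for $t\ll0$, there is exactly one exponentially decaying
path $a(t)$ for which $\iota_t$ satisfies \eqref{normal}.
\end{lemma}

\begin{proof}
The map $\partial_aI$ sends $\eta$ to the space of holomorphic sections of
$I^*T\cM$, and $d\Pi\circ\partial_aI$ is the identity. By Lemma \ref{fields}
the two spaces have the same dimension, so $d\Pi$ is injective on the second.
By \eqref{R}, equation \eqref{normal} is therefore equivalent to
$\dot a=-d\Pi(\mathcal R(J,v,a))$. We have
$\mathcal R(J_0,X,a)=[X,a]+O(|a|^2)$. So the equation reads
$$\dot a=A_\eta a+q(t,a),\qquad |q(t,0)|\le Ce^{\varepsilon t},\quad
|\partial_aq|\le C(e^{\varepsilon t}+|a|).$$
Since $A_\eta\le0$, its exponentially decaying solutions are the fixed points
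of
$$a\mapsto\int_{-\infty}^te^{(t-s)A_\eta}q(s,a(s))\,ds.$$
For $0<\varepsilon'<\varepsilon$ and $t_1\ll0$, this is a contraction of
$\{a:|a(t)|\le e^{\varepsilon't}\text{ for }t\le t_1\}$.
\end{proof}

The second variation may have a kernel, so exponential convergence needs a
proof. It comes from the entropy bound of Section 2.

\begin{lemma}\label{fast}
A solution which comes out of $x_0$ has a modified flow for which $x(t)-x_0$
and $v_t-X$ decay exponentially.
\end{lemma}

\begin{proof}
By monotonicity, $e(t)\ge0$, and $e(t)\to0$ as $t\to-\infty$. Choose $t_*$
with $C\Psi(t_*)<r_0/2$, where $C$ is as in \eqref{len2}. For large $i$,
start a modified flow near $x_0$ at time $t_i$. By \eqref{short} and
\eqref{len2}, it stays in $\cU_{r_0}$ until time $t_*$. So every
$(\tilde g(t),J_N)$ with $t\le t_*$ is isomorphic to a member of $\cU_{r_0}$,
and a modified flow $x(t)$ is defined on $(-\infty,t_*]$. By \eqref{len1} it
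converges smoothly as $t\to-\infty$, and its limit is isomorphic to $x_0$.
After applying a fixed diffeomorphism, we have
\begin{equation}\label{tail}
\|x(t)-x_0\|_{C^l}\le C_l\,e(t)^\kappa .
\end{equation}

Write $I(J(t),0)=(G_t,\tau(t))$. By Lemma \ref{growth},
$|\tau_+(t)|\le Ce^{ct}$ for $t\ll0$. By elliptic regularity for holomorphic
maps, $G_t\to\mathrm{id}$ smoothly. Hence the K\"ahler form of $G_{t*}x(t)$ is
$$\omega_0+e^t\alpha_{\tau(t)}+\ddb\chi_t\quad\text{on }M_{\tau(t)},$$
where $\alpha\in H^2(M,\R)$ is fixed and $\chi_t\to0$ smoothly. Compare it
with the form $\omega_0+\ddb\chi_t$ on $M_{\tau(t)-\tau_+(t)}$. The two
metrics differ by $O(|\tau_+(t)|+e^t)$ in $C^{k,\gamma}$. The second has
entropy at most $\lambda_0$, by Corollary \ref{local}. Since $\lambda$ is
Lipschitz near $g_0$ by (A),
$$0\le e(t)\le C(e^{ct}+e^t).$$
By \eqref{tail}, $x(t)-x_0$ decays exponentially. So does $v_t-X$, by (A),
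elliptic regularity and interpolation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ancient}]
Apply Lemma \ref{correct} to the modified flow of Lemma \ref{fast}. The maps
$I(J(t),a(t))$ converge exponentially to $I_0$ in $C^{2,\gamma}$, and hence in
every $C^l$ by elliptic regularity and interpolation. So every solution which
comes out of $x_0$ has a normal form. The group $K$ preserves $\cX$, so it
acts on the normal forms of a solution, and it acts on their data in the
natural way. In view of Lemma \ref{exist}, it remains to show that two normal
forms $\iota_t$ and $\iota'_t$ of one solution differ by an element of $K$.

Put $G_t=F'_t\circ F_t^{-1}$. This is a holomorphic isometry between the
structures $(g(t),J_{\tau(t)})$ and $(g'(t),J_{\tau'(t)})$ given by the two
normal forms. In particular, it is bounded in every $C^l$. By \eqref{normal},
$$\partial_tG_t=X_{\tau'(t)}\circ G_t-dG_t(X_{\tau(t)}).$$
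The isometry $G_t$ carries $\frac12\nabla f_{g(t)}$ to
$\frac12\nabla f_{g'(t)}$. These fields differ from $X_{\tau(t)}$ and
$X_{\tau'(t)}$ by exponentially decaying terms. Hence $G_t$ converges
exponentially to some $\sigma\in K$. Replacing $\iota'_t$ by
$\sigma^{-1}\iota'_t$, we may assume $\sigma=\mathrm{id}$. By Lemma
\ref{gauge},
$$\iota_t=I(J_{\tau(t)},0)\circ F_t,\qquad
\iota'_t=I(J_{\tau(t)},a(t))\circ F_t,$$
where $a(t)$ decays exponentially. Lemma \ref{correct}, with $\rho_t=F_t$,
gives $a=0$. The remaining assertions follow from the definition of a normal
form.
\end{proof}

\section{Examples}

Let $P$ be Pasquier's horospherical $G_2$-manifold \cite{Pas}. It is a Fano
manifold of dimension $7$, it is horospherical of rank one, and its
automorphism group is not reductive. By \cite{PP}, $H^1(P,\Theta)=\C$, and $P$
deforms to the orthogonal Grassmannian $\mathrm{Gr}_q(2,7)$. Every
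horospherical Fano manifold admits a soliton \cite{De}. The soliton on $P$ is
not Einstein, by Matsushima's theorem. Its instability was observed in
\cite{WZ,TZZ}.

\begin{corollary}\label{pasq}
For $P$ we have $H=H_+$. Apart from the soliton itself, exactly one canonical
solution comes out of it, up to isomorphism and translation of time. This
solution lives on $\mathrm{Gr}_q(2,7)$, exists for all $t\in\R$, and converges
modulo diffeomorphisms to the homogeneous K\"ahler-Einstein metric as
$t\to+\infty$.
\end{corollary}

\begin{proof}
By \eqref{sol} and Jensen's inequality,
$\lambda_0<n+\log\operatorname{Vol}(g_0)$. The right side is the entropy of
the K\"ahler-Einstein metric on $\mathrm{Gr}_q(2,7)$. So $H_+\ne0$ by Theorem
\ref{equiv}. The set $H\setminus\{0\}$ is a single orbit of the group
generated by $T$ and the maps $e^{sA}$. Hence $M_\tau\cong\mathrm{Gr}_q(2,7)$
for all small $\tau\ne0$. Now apply Theorem \ref{ancient} and (C).
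\end{proof}

Hall and Murphy \cite{HM} found that the second variation vanishes on $H$ in
all the directions they computed. The next construction shows that it can be
negative definite.

\begin{proposition}
There is a compact K\"ahler-Ricci soliton $(M,x_0)$ with $H=H_-\ne0$. For any
such soliton and any small $\tau\ne0$, the manifold $M_\tau$ is not
biholomorphic to $M_0$ and admits no soliton, while the flow from any
canonical metric on $M_\tau$ converges smoothly to $x_0$ modulo
diffeomorphisms.
\end{proposition}

\begin{proof}
On a horospherical Fano manifold of rank one, the connected group of
equivariant automorphisms is $\C^*$. Let $D$ generate $\R_+\subset\C^*$. By
\cite{TZ1,TZ2}, we can choose the soliton invariant under $S^1$ and under a
maximal compact subgroup of the acting group. Then $X$ commutes with the
action, so $X=cD$ for some $c\in\R$. For an $S^1$-invariant volume form $\mu$
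with curvature $\Omega>0$, consider the moment map
$y=-\frac12\operatorname{div}_\mu D$. The Duistermaat-Heckman measure
$\mathrm{DH}=y_*\Omega^n$ does not depend on $\mu$. For $\mu=\nu$,
\eqref{sol} gives $f_0=2cy+\text{const}$. Since $\int y\,\nu=0$, we get
$$\int ye^{-2cy}\,\mathrm{DH}=0.$$
The left side is strictly decreasing in $c$. So $c$ has the sign of
$\int y\,\mathrm{DH}$.

Orient the $\C^*$-action on $P$ so that its constant $c_P$ is positive. By
Corollary \ref{pasq}, $\C^*$ acts on $H^1(P,\Theta)$ with a weight $w>0$. Fix
an integer $j>2c_P$, and put
$$M=\big((\C^{m+1}\setminus\{0\})\times P\big)/\C^*,\qquad
s\cdot(z,p)=(sz,s^jp).$$
This is a bundle $q:M\to\PP^m$ with fibre $P$, and it is horospherical of
rank one under $SL_{m+1}\times G_2\times\C^*$. Reduce its structure group to
$S^1$, and take the product of the Fubini-Study volume form with the soliton
measure of $P$. The curvature of this volume form is the K\"ahler form of $P$
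on the fibres, plus $(m+1-jy)\omega_{FS}$ on the horizontal spaces, where
$\omega_{FS}=\ddb\log|z|^2$. So $M$ is Fano for large $m$, and
$\mathrm{DH}_M$ is a positive multiple of
$(1-\frac{jy}{m+1})^m\,\mathrm{DH}_P$. As $m\to\infty$,
$$\int y\Big(1-\frac{jy}{m+1}\Big)^m\mathrm{DH}_P\to
\int ye^{-jy}\,\mathrm{DH}_P<0 .$$
Hence $c_M<0$ for large $m$.

The sheaf $q_*T_{M/\PP^m}$ is a sum of line bundles, and
$R^1q_*T_{M/\PP^m}=\mathcal O(jw)$. All vector fields on $\PP^m$ lift to $M$,
and $H^1(M,q^*T\PP^m)=0$. For $m\ge3$, the Leray spectral sequence gives
$$H^1(M,\Theta)=H^0(\PP^m,\mathcal O(jw))\ne0 .$$
The fibrewise $\C^*$ acts on this space with weight $w$. Thus $A=c_Mw<0$.

Now let $x_0$ be any soliton with $H=H_-$. By $(*)$, the modified flow from
$x_\tau$ stays in a small $\cU_r$ and converges. By \eqref{ode} and Lemma
\ref{fields}, $\tau(t)\to0$. So the limit is a soliton on a manifold
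biholomorphic to $M_0$, and it is isomorphic to $x_0$ by \cite{TZ1,TZ2}. By
(C), the same holds for every canonical initial metric. Next,
$H^0(M_\tau,\Theta)$ is the kernel of $d\pi$ on $H^0(M_\tau,T\cM|_{M_\tau})$,
and $d\pi(\cX)=A\tau\ne0$. So $\dim H^0(M_\tau,\Theta)<\dim\eta$, and
$M_\tau\not\cong M_0$. A soliton on $M_\tau$ would be its own limit under the
flow, so there is none.
\end{proof}

The product of this soliton with $P$ has both $H_-\ne0$ and $H_+\ne0$.

\bigskip
\noindent{\bf Notes.} The model for Theorem \ref{main} is Kirwan's
stratification by the norm square of a moment map \cite{Ki}. The idea of
following the K\"ahler-Ricci flow in a finite dimensional parameter space
appears in \cite{CSW}. The algebraic counterpart of $\Lambda$ is studied in
\cite{DS,HL,BLXZ}. When the limit is a smooth K\"ahler-Einstein metric, Lam
\cite{La} has obtained much finer asymptotics for the flow; we do not address
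sharp rates here.

Wilkin \cite{Wi} described unstable sets by deformation spaces for the
Yang-Mills-Higgs flow. In the Riemannian setting, ancient Ricci flows with a
smooth compact tangent shrinker were recently parametrized by Y.~Li
\cite{Li}. Slowly converging solutions occur there, already on $\C\PP^2$, and
Li shows that these examples are not K\"ahler. Theorem \ref{ancient}
identifies the K\"ahler solutions and their complex structures for every
compact K\"ahler-Ricci soliton, and shows that none of them is slow.
Deformations of rank one horospherical manifolds of Picard number two, a
class which contains the bundles of Section 5, are studied in \cite{PV}.

\end{document}
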